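\documentclass[11pt,a4paper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\caA}{\mathcal{A}}
\newcommand{\caB}{\mathcal{B}}
\newcommand{\caC}{\mathcal{C}}
\newcommand{\caF}{\mathcal{F}}
\newcommand{\caH}{\mathcal{H}}
\newcommand{\caK}{\mathcal{K}}
\newcommand{\caM}{\mathcal{M}}
\newcommand{\caN}{\mathcal{N}}
\newcommand{\caR}{\mathcal{R}}
\newcommand{\tR}{\widetilde{\mathcal{R}}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\SSS}{\mathsf{SSS}}
\newcommand{\DHR}{\mathsf{DHR}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\rev}{\mathrm{rev}}
\newcommand{\bt}{\mathbin{\bar\otimes}}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\Res}{Res}
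\DeclareMathOperator{\Irr}{Irr}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\id}{id}

\begin{document}

\title{Sector Theory Beyond Levin-Wen Models \\ Infinite Sectors and Chiral Anyons}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Bols and Kj\ae r identified the finite superselection sectors of a Levin-Wen model with the Drinfeld center $Z(\caC)$. We extend their theorem in two directions. First, we show that every sector of a Levin-Wen model, finite or not, is a direct sum of irreducible ones. Second, we go beyond Drinfeld centers. For every completely rational conformal net $\caN$ we construct a translation invariant, finite range Hamiltonian for finite dimensional spins on $\Z^2$ with a gapped ground state. This state satisfies approximate Haag duality, all of its sectors are direct sums of irreducible ones, and there is a unitary braided monoidal equivalence
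$$\SSS_f \simeq \Rep \caN .$$
The chiral semion, Ising, Fibonacci and $SU(N)_k$ anyon theories all arise in this way.
\end{abstract}

\section{Introduction}

Sector theory attaches a braided $\rm C^*$-tensor category $\SSS$ to a gapped ground state of a planar spin system, provided the state satisfies approximate Haag duality \cite{Naa,Oga}. This category describes the anyons of the state and is constant on its gapped phase. A basic question in the classification of phases is therefore which categories occur. One expects every unitary modular tensor category (UMTC) to occur as the subcategory $\SSS_f$ of finite sectors, and one expects $\SSS_f$ to determine $\SSS$.

For the Levin-Wen model of a unitary fusion category $\caC$, Bols and Kj\ae r classified the irreducible sectors \cite{BK1} and proved $\SSS_f\simeq Z(\caC)$, assuming bounded spread Haag duality \cite[Theorem 1.1]{BK2}. Haag duality for these models is now known \cite{OPR,NPW}, see also \cite{LvL,KO}. Two limitations remain. The theorem does not describe infinite sectors, which are conjectured in \cite[Section 2.2]{BK2} to be direct sums or integrals of finite ones. More seriously, it produces only Drinfeld centers. Chiral anyon theories are not believed to occur in any commuting projector model with finite dimensional spins \cite{Kit,KS}, so for them even the spectral gap needs a proof.

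In this paper we address both points. For a completely rational conformal net $\caN$, let $\Rep\caN$ be its UMTC of finite index representations \cite{KLM}, and let $(\Rep\caN)^{\rev}$ be the same category with the reversed braiding.

\begin{theorem}\label{thm:main}
Let $\caC$ be a unitary fusion category and let $\caN_+,\caN_-$ be completely rational conformal nets, not all three trivial. There is a translation invariant Hamiltonian for finite dimensional spins on $\Z^2$, with one interaction term on each face, which has a pure, translation invariant, gapped ground state with the following properties.
\begin{enumerate}[label=(\roman*)]
\item It satisfies approximate Haag duality.
\item Every object of $\SSS$ is a countable direct sum of simple objects.
\item There is a unitary braided monoidal equivalence
$$\SSS_f\simeq Z(\caC)\boxtimes\Rep\caN_+\boxtimes(\Rep\caN_-)^{\rev}.$$
\end{enumerate}
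If $\caN_\pm$ are trivial, these are the Levin-Wen Hamiltonian of $\caC$ and its frustration free ground state.
\end{theorem}

We prove this in Section \ref{sec:proof}. When $\caN_\pm$ are trivial, (i) and (iii) are the results quoted above, and we use them as input. Statement (ii) then proves the conjecture of \cite{BK2} and shows that no direct integrals are needed. Most of our work concerns the nets. Completely rational examples include $SU(N)_k$ \cite{Xu}, the Virasoro nets with $c<1$ \cite{KL}, and their finite index extensions, such as the Fibonacci net $(G_2)_1\supset SU(2)_{28}$. By the recent preprint \cite{OAI}, the module category of every simple unitary strongly rational vertex operator algebra is also of the form $\Rep\caN$. Our proofs do not depend on that result.

Chiral lattice states have been built from conformal field theory before, using infinite dimensional spins. Sopenko \cite{Sop} constructed such states from vertex operator algebras, and \cite{BK2} points to them as a target for sector theory. Closest to our work, Jones, Sopenko and Thorngren \cite{JST} use holomorphic conformal nets to obtain quantum cellular automata and chiral invertible states with finite range correlations. Our first step is of the same kind. We use the split property and the sewing theory of Bartels, Douglas and Henriques \cite{BDH1,BDH2} to define a commuting projector model with infinite dimensional spins for any completely rational net. We then compute its sector theory. Finally, we show that compressing the projectors to finite dimensional spins preserves the gap and the phase. We are not aware of an earlier gapped model with finite dimensional spins for which $\SSS_f$ has been shown to be a UMTC other than a Drinfeld center.

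Theorem \ref{thm:main} falls short of showing that \emph{every} UMTC occurs. It reduces that statement to the conjecture that every UMTC is of the form $\Rep\caN$, which we do not prove. Also, our Hamiltonians involve unitaries that are not given explicitly, and we have no numerical bound on the dimension of the spins.

The paper is organised as follows. Section \ref{sec:setting} sets up sector theory for spins of any dimension, and Section \ref{sec:LW} treats the infinite sectors of Levin-Wen models. We define the model of a conformal net in Section \ref{sec:model} and compute its fusion and braiding in Section \ref{sec:fusion}. Section \ref{sec:gap} passes to finite dimensional spins, and Section \ref{sec:proof} assembles the proof. Appendix \ref{app} proves the invariance of sector theory in the generality we need.

\tableofcontents

\section{Spin systems and their categories of superselection sectors}\label{sec:setting}

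\subsection{Observables and ground states}

Each vertex $v\in\Z^2$ carries a separable Hilbert space $\caH_v$ of dimension at least two, possibly infinite. For finite $V\subset \Z^2$ put $\caH_V=\bigotimes_{v\in V}\caH_v$ and $\caA_V=B(\caH_V)$. For any $X\subset\mathbb{R}^2$, let $\caA_X^{\loc}$ be the union of the $\caA_V$ with $V\subset X$, and let $\caA_X$ be its norm closure. We drop $X$ if it is the whole plane. A graph or a set of faces used as a subscript stands for its set of vertices. All states and representations are normal on each $\caA_V$, and all representations act on separable spaces.

A state $\omega$ is a \emph{gapped ground state} of a bounded finite range interaction with formal Hamiltonian $H$ if, for some $g>0$,
\begin{equation}\label{eq:gap}
\omega(x^*[H,x])\ge g\,\big(\omega(x^*x)-|\omega(x)|^2\big)\qquad\text{for all }x\in\caA^{\loc}.
\end{equation}

\subsection{The category of superselection sectors}

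Cones are open or closed and have opening angle in $(0,2\pi)$, so the complement of a cone is a cone. Let $\Lambda_\varepsilon$ be the cone $\Lambda$ with its opening angle increased by $2\varepsilon$. We write $\Lambda\Subset\Lambda'$ if $\Lambda_\varepsilon\subset\Lambda'$ for some $\varepsilon>0$.

Let $\omega$ be a pure state with GNS triple $(\pi_0,\caH,\Omega)$. We identify $\caA$ with $\pi_0(\caA)$. The algebras $\caR_X=\caA_X''$ are factors. The cone algebras $\caR_\Lambda$ are infinite factors for all states in this paper. This is clear for infinite dimensional spins, and it holds for pure gapped ground states of finite dimensional spins by \cite[Lemma 5.3]{Oga}. We make it a standing assumption. The state satisfies \emph{approximate Haag duality} if
\begin{equation}\label{eq:HD}
\caR_{\Lambda^c}'\subset\caR_{\Lambda'}\qquad\text{whenever }\Lambda\Subset\Lambda'.
\end{equation}
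For finite dimensional spins this is equivalent to Ogata's definition \cite[Theorem 2.5]{AHD}.

An \emph{anyon representation} is a representation $\pi$ whose restriction to $\caA_\Lambda$ is unitarily equivalent to that of $\pi_0$ for every cone $\Lambda$. It is \emph{localized} in $\Lambda$ if it equals $\pi_0$ on $\caA_{\Lambda^c}$.

\begin{lemma}\label{lem:basic}
\begin{enumerate}[label=(\alph*)]
\item If $\pi\neq0$ and $\pi|_{\caA_\Lambda}$ extends normally to $\caR_\Lambda$ for every cone $\Lambda$, then $\pi$ is an anyon representation. In particular, nonzero subrepresentations of anyon representations are anyon representations.
\item If $x\in\caR_{X^c}'$ and $F$ is finite, then $\dist(x,\caR_X)=\dist(x,\caR_{X\cup F})$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Both $\pi(\caA_\Lambda)'$ and $\caR_\Lambda'$ contain a unital copy of the infinite factor $\caR_{\Lambda^c}$. Two normal representations of a factor on separable spaces are unitarily equivalent if both commutants are infinite.

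(b) We follow \cite[Lemma 2.2]{AHD}. Slicing with a normal state on the type I factor $\caA_{F\setminus X}$ is a contraction that fixes $x$ and maps $\caR_{X\cup F}$ into $\caR_X$.
\end{proof}

By (b), bounded spread Haag duality implies \eqref{eq:HD}.

We take south as the forbidden direction, and call a cone \emph{allowed} if its closed arc of directions avoids it. Let $\caB$ be the norm closure of the union of the allowed cone algebras. Under \eqref{eq:HD}, an anyon representation localized in an allowed cone extends uniquely to an endomorphism of $\caB$ that is normal on allowed cone algebras. These endomorphisms are the objects of $\SSS$. The morphisms are their intertwiners, and the tensor product is composition. If $\rho,\sigma$ are localized in $\Lambda$, their braiding is
\begin{equation}\label{eq:braiding}
b_{\rho,\sigma}=V^*\rho(V).
\end{equation}
Here $V$ is a unitary intertwiner from $\sigma$ to an object localized in an allowed cone $\Delta$ that lies clockwise from $\Lambda$, with $\Lambda_\varepsilon\cap\Delta_\varepsilon=\emptyset$ for some $\varepsilon>0$. This is the construction of \cite[Section 2.2]{BK2} with $\Lambda_\varepsilon$ in place of $\Lambda^{+s}$; see also \cite[Remark 2.7]{AHD}. It does not use the dimension of the spins. The objects with finite dimensional endomorphism space form the full subcategory $\SSS_f$. We ignore zero objects throughout.

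\begin{definition}
A pure state is \emph{discrete} if each of its anyon representations is a direct sum of irreducible representations. It \emph{realises} a UMTC $\caM$ if it is discrete, satisfies \eqref{eq:HD}, and admits a unitary braided monoidal equivalence $\SSS_f\simeq\caM$.
\end{definition}

\subsection{Finite energy representations}

Suppose that $B_f\in\caA_f$ are commuting projectors, one for each face $f$, with $\omega(B_f)=1$. For a finite set $R$ of faces and a representation $\pi$, put
$$B_R=\prod_{f\in R}B_f,\qquad Q^\pi_R=\prod_{f\notin R}\pi(B_f)\in\pi(\caA)''.$$
We say that $\pi$ has \emph{finite energy} if $Q_R^\pi\uparrow1$ as $R$ exhausts the faces. We write $Q_R=Q_R^{\pi_0}$. The next lemma is a version of an argument in the completeness proofs of \cite{BV,BK1}.

\begin{lemma}\label{lem:finite energy}
Every anyon representation has finite energy.
\end{lemma}

\begin{proof}
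For local $x$ we have $Q_Rx\Omega=x\Omega$ once $R$ is large, so $\pi_0$ has finite energy. Choose two half-planes $\Lambda_1,\Lambda_2$ such that each face lies in at least one of them. An anyon representation $\pi$ is equivalent to $\pi_0$ on $\caA_{\Lambda_i}$. Hence $\prod_{f\subset\Lambda_i,\,f\notin R}\pi(B_f)\uparrow1$ for $i=1,2$. The product of these two projectors is $Q_R^\pi$.
\end{proof}

\subsection{Stacking and quasi-local automorphisms}

The stack of two systems has on-site spaces $\caH^1_v\otimes\caH^2_v$. For the irreducible sectors of stacks, compare \cite{BGNW}.

\begin{lemma}\label{lem:stacking}
Let $\omega=\omega_1\otimes\omega_2$ be a stack of pure states.
\begin{enumerate}[label=(\alph*)]
\item The state $\omega$ satisfies \eqref{eq:HD} if and only if both $\omega_i$ do. The same holds for discreteness.
\item If $\omega$ has both properties, then $\SSS_f(\omega)\simeq\SSS_f(\omega_1)\boxtimes\SSS_f(\omega_2)$.
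\item A pure product state realises the trivial UMTC.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $\caR_X=\caR^1_X\bt\caR^2_X$, so the claim about \eqref{eq:HD} follows from the commutation theorem for tensor products. Tensoring an anyon representation of one layer with the vacuum of the other gives an anyon representation with isomorphic commutant. So discreteness passes from $\omega$ to $\omega_i$.

Conversely, let both $\omega_i$ be discrete and let $\pi$ be an anyon representation of $\omega$. By Lemma \ref{lem:basic}(a), its restriction to the first layer is an anyon representation. It is therefore of the form $\bigoplus_a\pi_a\otimes1_{\caK_a}$ with inequivalent irreducible $\pi_a$. The second layer acts on the multiplicity spaces $\caK_a$, again by anyon representations. Thus $\pi$ is a direct sum of tensor products of irreducible anyon representations. This proves (a).

It also shows that the fully faithful functor $\rho_1\boxtimes\rho_2\mapsto\rho_1\otimes\rho_2$ is essentially surjective onto $\SSS_f(\omega)$. The functor respects composition. It respects \eqref{eq:braiding} because $V$ can be taken to be a tensor product. This proves (b).

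A pure product state satisfies Haag duality for every region. Let $B_f$ project onto the product vector on $f$. In a finite energy representation the range of $Q^\pi_\emptyset$ is cyclic, since matrix units of a local algebra reset any finite set of spins. Also $Q^\pi_\emptyset\pi(x)Q^\pi_\emptyset=\omega(x)Q^\pi_\emptyset$. So $\pi$ is a multiple of $\pi_0$, and (c) follows from Lemma \ref{lem:finite energy}.
\end{proof}

We call an automorphism $\alpha$ of $\caA$ \emph{quasi-local} if $\alpha^{\pm1}$ are limits of inner automorphisms, uniformly on the unit ball of each $\caA_V$, and there is a constant $c$ with
\begin{equation}\label{eq:quasilocal}
\dist\big(\alpha^{\pm1}(x),\caA_Y\big)\le c\,\|x\|\sum_{v\in X,\ v'\notin Y}(1+|v-v'|)^{-6}
\end{equation}
for all $X\subset Y\subset\Z^2$ and $x\in\caA_X$. For finite dimensional spins, the invariance of sector theory under the automorphisms that define gapped phases is due to Ogata \cite{Oga}. We need it for infinite dimensional spins, so we prove the following in Appendix \ref{app}.

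\begin{proposition}\label{prop:invariance}
Let $\alpha$ be quasi-local, and suppose that $\omega$ and $\omega\circ\alpha$ have infinite cone algebras. If $\omega$ realises $\caM$, then so does $\omega\circ\alpha$.
\end{proposition}

\section{Infinite sectors of Levin-Wen models}\label{sec:LW}

In this section $B_f$ are the Levin-Wen projectors of $\caC$, as in \cite{BK2}. Let $R_m$ be the set of faces in $[-m,m]^2$, and let $C=R_n\setminus R_m$ with $n\geq m+2\ge3$. We use the description of annular skein subspaces in \cite[Propositions 3.4 and 4.6]{BK1}, which is recalled in \cite[Section 3]{BK2}. The Tube algebras of the outer and inner boundary of $C$ act by operators that commute with $B_C$ and are supported on the boundaries of $[-n,n]^2$ and $[-m,m]^2$ respectively. Under these actions
\begin{equation}\label{eq:LW annulus}
B_C\caH_C\simeq\bigoplus_{X\in\Irr Z(\caC)}M^{\rm out}_{\bar X}\otimes M^{\rm in}_X,
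\end{equation}
where the $M_X^{\rm out}$, and likewise the $M^{\rm in}_X$, are pairwise inequivalent irreducible modules.

\begin{proposition}\label{prop:LW}
The Levin-Wen ground state is discrete.
\end{proposition}

\begin{proof}
Fix $m$. Given a local $x$, take $n$ so large that $x$ is supported in $(-n,n)^2$. Then $B_CxB_C$ acts on $B_C\caH_C\otimes\caH_{(-m,m)^2}$ and commutes with the outer Tube action. By \eqref{eq:LW annulus}, the commutant of that action is generated by the inner Tube action and $\caA_{(-m,m)^2}$. Hence $B_CxB_C=yB_C$ for some $y\in\caA_{[-m,m]^2}$.

Let $\pi$ be an anyon representation and put $Q=Q^\pi_{R_m}$. Since $Q\le\pi(B_C)$, we get $Q\pi(x)Q=Q\pi(y)Q$. Therefore $Q\pi(\caA)''Q=Q\pi(\caA_{[-m,m]^2})Q$ is finite dimensional, and $Q$ is a finite sum of minimal projectors of $\pi(\caA)''$. By Lemma \ref{lem:finite energy} we have $Q\uparrow1$ as $m\to\infty$. So $\pi(\caA)''$ is atomic, which means that $\pi$ is a direct sum of irreducible representations.
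\end{proof}

\section{The lattice model of a conformal net}\label{sec:model}

\subsection{Summary of conformal nets}

Fix a nontrivial completely rational conformal net $\caN$. That is, $\caN$ is a diffeomorphism covariant net on the circle which is split, is strongly additive, and has finite two-interval index \cite{KLM}. We use its coordinate free form \cite[Section 4]{BDH1}. This assigns a type III factor $\caN(I)$ to each compact oriented interval, functorially under embeddings.

All our circles are concatenations of oriented unit intervals, with the smooth structure given by arc length. For an interval $I$ in a circle $S$, let $I'$ be the closure of its complement. An \emph{$S$-sector} is a separable Hilbert space with compatible normal actions of the algebras $\caN(I)$, $I\subset S$. We need the following known facts.

\begin{enumerate}[label=(N\arabic*)]
\item\label{N1} \emph{Locality, strong additivity, splitting.} Intervals with disjoint interiors have commuting algebras. If an interval is cut into finitely many pieces, their algebras generate its algebra. For disjoint intervals $I_1,I_2\subset S$, the actions on a sector extend normally to $\caN(I_1)\bt\caN(I_2)$.

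\item\label{N2} \emph{Irreducible sectors} \cite{KLM,BDH1}. There are finitely many irreducible $S$-sectors $H_a(S)$, and every sector is a direct sum of copies of these. The vacuum sector $H_0(S)$ is preserved, up to isomorphism, by orientation preserving diffeomorphisms of circles. For $I\subset S$ it is isomorphic to the standard form $L^2\caN(I)$, with $\caN(I')$ acting from the right through any chosen reflection of $S$ that exchanges $I$ and $I'$. In particular $\caN(I)'=\caN(I')$ on $H_0(S)$.

\item\label{N3} \emph{Patching} \cite[Lemma 1.9]{BDH1}. Suppose the interiors of intervals $I_i$ cover $S$, and each $\caN(I_i)$ acts on a given Hilbert space. If the actions agree on overlaps, and subintervals with disjoint interiors act by commuting algebras, then the actions extend to an $S$-sector.

\item\label{N4} \emph{The annulus} (\cite{KLM}, in the form of \cite[Section 3]{BDH1}). Identify disjoint intervals $I_1,I_2\subset S$ with disjoint intervals of a second circle $\tilde S$, by orientation reversing diffeomorphisms that are isometric near the endpoints. The remaining four intervals join up to two circles $S_1,S_2$. The Connes fusion then satisfies
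$$H_0(\tilde S)\boxtimes_{\caN(I_1)\bt\caN(I_2)}H_0(S)\simeq\bigoplus_aH_a(S_1)\otimes H_{\bar a}(S_2),$$
compatibly with the actions of those four intervals. We only use that $a\mapsto\bar a$ is a bijection with $\bar0=0$.

\item\label{N5} \emph{Localized endomorphisms} \cite{GF,KLM}. For an interval $C$, let $\DHR(C)$ be the tensor category of unital normal endomorphisms of $\caN(C)$ that are trivial near both endpoints. Each object $\rho$ extends to $\caN(J)$ for any interval $J\supset C$, acting trivially outside $C$, and morphisms intertwine the extensions. An $S$-sector $\caK$ with $C\subset S$ has a twist $\caK^\rho$, on which $\caN(C)$ acts through $\rho$ and $\caN(C')$ acts as before. The functor $\rho\mapsto H_0(S)^\rho$ is a unitary equivalence onto the nonzero $S$-sectors.
\end{enumerate}

To define the braiding of $\DHR(C)$, choose an interval $J\subset S$ containing $C$ and a second interval $C_2$ that comes after $C$. Choose $\sigma_2\in\DHR(C_2)$ and a unitary intertwiner $w:H_0(S)^\sigma\to H_0(S)^{\sigma_2}$. Then $w\in\caN(J)$, and
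\begin{equation}\label{eq:net braiding}
\beta_{\rho,\sigma}=w^*\rho(w).
\end{equation}
The finite direct sums of irreducible objects form the UMTC $\Rep\caN$. The opposite convention for $\beta$ would only exchange $\caN_+$ and $\caN_-$ in Theorem \ref{thm:main}.

\subsection{Local degrees of freedom}

Thicken each vertex $v$ of $\Z^2$ to a disk and each edge to a band. The boundary $S_v$ of the disk consists of four \emph{feet} $I_{v,e}$, where the bands attach, alternating with four \emph{corners}. Each band has two \emph{sides}. We call feet, corners and sides \emph{arcs}, and give each of them length one.

A finite subgraph $G$ determines a surface made of its disks and bands. We give the boundary circles of this surface the boundary orientation and call them the \emph{circles of $G$}. They consist of the corners at the vertices of $G$, the sides of the edges of $G$, and the feet at vertices of $G$ of edges not in $G$. If $G$ is connected, its circles correspond to its faces as a plane graph, including the outer one. A face $f$ of $\Z^2$ gives a clockwise circle $S_f$ with four corners and four sides. A single edge $e=vv'$ has one circle $S_e$, made of $I'_{v,e}$, $I'_{v',e}$ and the two sides of $e$.

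We put
$$\caH_v=H_0(S_v).$$
The algebras of feet and corners then act on single spins. To let the sides act as well, note that $I'_{v,e}$ and $I'_{v',e}$ are disjoint in $S_e$. By \ref{N1}, the type III factor $\caN(I'_{v,e})\bt\caN(I'_{v',e})$ acts normally on both $\caH_v\otimes\caH_{v'}$ and $H_0(S_e)$. So there is a unitary
$$u_e:\caH_v\otimes\caH_{v'}\to H_0(S_e)$$
that intertwines the two actions. We choose the $u_e$ translation invariantly and use them to regard $\caH_v\otimes\caH_{v'}$ as the vacuum sector of $S_e$. By locality and \ref{N2}, the algebras of the two sides of $e$ then lie in
\begin{equation}\label{eq:Ne}
\caN_e:=\caN(I_{v,e})\bt\caN(I_{v',e})\subset\caA_{\{v,v'\}}.
\end{equation}

\begin{lemma}\label{lem:circles}
For each circle $S$ of a finite subgraph $G$, the actions of the arcs of $S$ extend uniquely to an $S$-sector structure on $\caH_G$. The actions of different circles of $G$ commute.
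\end{lemma}

\begin{proof}
Distinct feet and corners have commuting algebras. By \eqref{eq:Ne}, a side of $e$ commutes with all corners, and with the feet and sides of all other edges. The two sides of $e$ commute on $H_0(S_e)$. The circles of $G$ never contain both a foot and a side of the same edge. So all their arcs commute pairwise.

Cover $S$ by the intervals consisting of a foot or side together with its two neighbouring corners. Each of these lies in some $S_v$ or $S_e$, so its algebra acts. The actions agree on the overlaps, which are corners. Cutting subintervals at the endpoints of arcs and using strong additivity gives the commutation hypothesis of \ref{N3}. Uniqueness also follows from strong additivity.
\end{proof}

Let $\caN(S)\subset\caA^{\loc}$ be the von Neumann algebra generated by the arcs of $S$. It is supported on the vertices that $S$ visits, and it does not otherwise depend on $G$. By \ref{N2}, it is the direct sum of the $B(H_a(S))$ over those $a$ that occur in $\caH_G$.

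A unit vector $\xi\in H_0(S)$ defines a projector in $\caN(S)$, which acts as $|\xi\rangle\langle\xi|$ on each copy of $H_0(S)$ and as zero on the other irreducible sectors. We call it a \emph{cap} of $S$. For each face $f$ we choose a cap $B_f$ of $S_f$, translation invariantly. By Lemma \ref{lem:circles},
$$H_\caN=-\sum_fB_f$$
is a commuting projector Hamiltonian.

\subsection{The Capping Lemma}

\begin{lemma}\label{lem:tree}
If $T$ is a finite tree with circle $S_T$, then $\caH_T\simeq H_0(S_T)$.
\end{lemma}

\begin{proof}
This holds for a single vertex. Suppose it holds for $T$, and attach a new vertex $v'$ by an edge $e=vv'$. Choose a diffeomorphism $\phi:S_T\to S_v$ that is the identity on $I_{v,e}$ and its two neighbouring corners. By \ref{N2}, it is implemented by a unitary $U:\caH_T\to\caH_v$. Then $U\otimes1$ intertwines the actions of $\caN_e$, hence those of the sides of $e$. So it implements the diffeomorphism $S_{T\cup e}\to S_e$ given by $\phi$ on the old arcs and by the identity on the new ones. Its target is the vacuum sector of $S_e$.
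\end{proof}

\begin{lemma}\label{lem:edge}
Let $e\notin G$ be an edge whose two feet lie on the same circle $S$ of $G$. Let $S_1,S_2$ be the two circles of $G\cup e$ that replace $S$.
\begin{enumerate}[label=(\alph*)]
\item If the sides of $e$ act on $H_0(S)$ through \eqref{eq:Ne}, then $H_0(S)\simeq\bigoplus_aH_a(S_1)\otimes H_{\bar a}(S_2)$.
\item For every cap $P$ of $S_1$ there are an isometry $W\in\caN(S)$ and an orientation preserving diffeomorphism $\phi:S_2\to S$ such that
$$WW^*=P,\qquad xW=W\phi(x)\quad\text{for all intervals }J\subset S_2\text{ and }x\in\caN(J).$$
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Write $e=vv'$. Choose reflections of $S_v$ and $S_{v'}$ that exchange the feet of $e$ with their complements and are isometric near the endpoints. By \ref{N2} they identify $\caH_v\otimes\caH_{v'}$ with $L^2\caN_e$, and $u_e$ becomes an isomorphism of right $\caN_e$-modules. Hence
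$$H_0(S)\simeq L^2\caN_e\boxtimes_{\caN_e}H_0(S)\simeq H_0(S_e)\boxtimes_{\caN_e}H_0(S).$$
On the right, the sides of $e$ act on the first factor. The arcs of $S$ other than the two feet act on the second factor. Now apply \ref{N4}.

(b) Choose a corner $C$ of $S_2$, and let $\phi$ be the identity on $C$. By \ref{N5}, each $H_b(S)$ is of the form $H_0(S)^\rho$ with $\rho\in\DHR(C)$. Twisting changes the action of no arc other than $C$, so (a) gives
$$H_b(S)\simeq\bigoplus_aH_a(S_1)\otimes H_{\bar a}(S_2)^\rho.$$
Thus $PH_b(S)$ is the $S_2$-sector $H_0(S_2)^\rho$. By \ref{N2}, so is the pullback of $H_b(S)$ along $\phi$. A unitary between these two sectors is an isometry $W_b\in B(H_b(S))$ with the required properties. Take $W=\bigoplus_bW_b\in\caN(S)$.
\end{proof}

\begin{lemma}[Capping]\label{lem:capping}
Let $G$ be a finite connected subgraph, and choose a cap $P_S$ for each of its circles. For any circle $S_1$, respectively any two circles $S_1\ne S_2$,
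$$\Big(\prod_{S\ne S_1}P_S\Big)\caH_G\simeq H_0(S_1),\qquad
\Big(\prod_{S\ne S_1,S_2}P_S\Big)\caH_G\simeq\bigoplus_aH_a(S_1)\otimes H_{\bar a}(S_2).$$
\end{lemma}

\begin{proof}
We use induction on the number of capped circles. If there are none, then $G$ is a tree, respectively a tree with one added edge. These cases are Lemmas \ref{lem:tree} and \ref{lem:edge}(a).

Otherwise let $S$ be a capped circle. The dual graph of $G$ is connected, so some edge $e$ has one side on $S$ and the other on a circle $\tilde S\ne S$. The graph $G\setminus e$ is connected, and in it $S$ and $\tilde S$ merge to one circle $M$. Lemma \ref{lem:edge}(b) gives a unitary $W:\caH_{G\setminus e}\to P_S\caH_G$ that carries the $M$-sector structure to the $\tilde S$-sector structure. In particular, $W^*P_{\tilde S}W$ is a cap of $M$. Since $W\in\caN(M)$, it commutes with all other circles. The claim for $G$ thus follows from the claim for $G\setminus e$.
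\end{proof}

\subsection{The ground state}

For a rectangle $D$ of faces, let $S_D$ be its outer circle and $D^\circ$ its set of interior vertices. Note that $\caN(S_D)$ commutes with $\caA_{D^\circ}$ and with all $B_f$, $f\in D$.

\begin{proposition}\label{prop:LTQO}
There is a unique state $\omega_\caN$ with $\omega_\caN(B_f)=1$ for all $f$. It is pure and translation invariant, and for every rectangle $D$,
\begin{equation}\label{eq:LTQO}
B_DxB_D=\omega_\caN(x)B_D\qquad\text{for all }x\in\caA_{D^\circ}.
\end{equation}
\end{proposition}

\begin{proof}
By the Capping Lemma, $B_D\caH_D\simeq H_0(S_D)$ is nonzero and irreducible under $\caN(S_D)$. So $B_DxB_D$ is a scalar multiple of $B_D$. The scalar does not change when $D$ is enlarged, and it is a normal state in $x$. This defines $\omega_\caN$. By \eqref{eq:LTQO}, any state with value one on all $B_f$ equals $\omega_\caN$. Uniqueness implies purity and translation invariance.
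\end{proof}

Until the end of Section \ref{sec:gap}, $(\pi_0,\caH,\Omega)$ is the GNS triple of $\omega_\caN$.

\begin{lemma}\label{lem:two faces}
For faces $l\ne r$, the algebras $\caN(S_l)$ and $\caN(S_r)$ act on $Q_{\{l,r\}}\caH$ as each other's commutants.
\end{lemma}

\begin{proof}
Let $D$ be a rectangle containing $l$ and $r$ in its interior. Let $Y_D$ be the space of $\caN(S_D)$-linear maps from $B_D\caH_D\simeq H_0(S_D)$ to $B_{D\setminus\{l,r\}}\caH_D$, viewed as elements of $\caA_D$. It is a Hilbert space with $y^*y'=\langle y,y'\rangle B_D$. Applying the Capping Lemma with a cap on $S_D$ gives
$$Y_D\simeq\bigoplus_aH_a(S_l)\otimes H_{\bar a}(S_r).$$
The map $y\mapsto y\Omega$ is isometric and commutes with both algebras. For $x\in\caA_{D^\circ}$ we have $Q_{\{l,r\}}x\Omega=y\Omega$ with $y=B_{D\setminus\{l,r\}}xB_D\in Y_D$. So the closure of $Q_{\{l,r\}}\caA_{D^\circ}\Omega$ is isomorphic to a sum of some of the finitely many summands above. These spaces increase with $D$ and have dense union in $Q_{\{l,r\}}\caH$, so they eventually equal it. On any such sum the two algebras are each other's commutants.
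\end{proof}

\subsection{Sweeping and Haag duality}

The next lemma moves all excitations in a region to a single face. A set of faces is \emph{connected} if it is connected through shared edges.

\begin{lemma}[Sweeping]\label{lem:sweeping}
For each finite connected set $R$ of faces with a chosen root $r\in R$, there is an isometry $W_R\in\caA_R$ such that $W_R=B_{R\setminus\{r\}}W_R$ and $W_R$ commutes with $\caN(S_f)$ for all $f\notin R$. If $L$ is another such set, disjoint from $R$, then $W_R$ commutes with $W_L$ and $W_L^*$.
\end{lemma}

\begin{proof}
For adjacent faces $f,g$, let $S_{fg}$ be the circle obtained by deleting their common edge. Lemma \ref{lem:edge}(b) gives an isometry $W_{f\to g}\in\caN(S_{fg})$ with range projector $B_f$. By Lemma \ref{lem:circles}, $\caN(S_{fg})$ commutes with $\caN(S_{f'})$ and $\caN(S_{f'g'})$ whenever $f',g'\notin\{f,g\}$.

Choose a spanning tree of $R$ rooted at $r$, and list the other faces as $f_1,\dots,f_k$ so that each $f_i$ precedes its parent $g_i$. Put $W_R=W_{f_k\to g_k}\cdots W_{f_1\to g_1}$. The projector $B_{f_i}$ commutes with the factors with index $j>i$, so $B_{f_i}W_R=W_R$.
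\end{proof}

\begin{proposition}\label{prop:HD}
The state $\omega_\caN$ satisfies approximate Haag duality.
\end{proposition}

\begin{proof}
Let $\Lambda\Subset\Lambda'$ and $T\in\caR_{\Lambda^c}'$. Take a bi-infinite self-avoiding lattice path that runs outside $\Lambda$, along its boundary and at bounded distance from it. The path divides the faces into connected sets $L$ and $R$. No vertex of $R$ lies in $\Lambda$, and all but finitely many vertices of $L$ lie in $\Lambda'$.

Choose finite connected sets $L_n\uparrow L$ and $R_n\uparrow R$ with fixed roots $l$ and $r$. Put $Q_n=Q_{L_n\cup R_n}$ and $Q=Q_{\{l,r\}}$. The operator $QW_{L_n}TW_{L_n}^*Q$ commutes with $\caN(S_r)$. By Lemma \ref{lem:two faces} it equals $t_nQ$ for some $t_n\in\caN(S_l)$ with $\|t_n\|\le\|T\|$.

The isometry $W=W_{L_n}W_{R_n}$ maps $Q_n\caH$ into $Q\caH$, and $T$ commutes with $W_{R_n}$. Therefore
$$Q_nTQ_n=Q_nW^*(W_{L_n}TW_{L_n}^*)WQ_n=Q_nW^*t_nWQ_n=Q_n(W_{L_n}^*t_nW_{L_n})Q_n.$$
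Since $Q_n\uparrow1$, the bounded sequence $W_{L_n}^*t_nW_{L_n}\in\caA_L$ converges weakly to $T$. So $T\in\caR_{\Lambda'\cup F}$ for a finite set $F$, and Lemma \ref{lem:basic}(b) gives $T\in\caR_{\Lambda'}$.
\end{proof}

\section{Fusion and braiding}\label{sec:fusion}

\subsection{Restriction to one face}

Fix a face $f$. For a finite energy representation $\pi$, let $\Res\pi$ be the range of $Q^\pi_{\{f\}}$, regarded as an $S_f$-sector. Intertwiners restrict to these ranges, so $\Res$ is a $*$-functor.

\begin{lemma}\label{lem:Res}
The functor $\Res$ is fully faithful, and $\caK_0:=\Res\pi_0\simeq H_0(S_f)$.
\end{lemma}

\begin{proof}
Put $Q=Q^\pi_{\{f\}}$. If $\psi=Q_R^\pi\psi$ for a finite connected set $R$ with root $f$, then $\pi(W_R)\psi\in\Res\pi$ and $\psi=\pi(W_R^*)\pi(W_R)\psi$. Such vectors are dense, so $\Res\pi$ is cyclic.

Let $D\ni f$ be a rectangle and $x\in\caA_{D^\circ}$. The operator $B_{D\setminus\{f\}}xB_{D\setminus\{f\}}$ commutes with $\caN(S_D)$. By the Capping Lemma it equals $yB_{D\setminus\{f\}}$ for some $y\in\caN(S_f)$. Hence $Q\pi(\caA)''Q=\pi(\caN(S_f))Q$.

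As $Q$ has central support one, restriction is an isomorphism from $\pi(\caA)'$ onto the commutant of $\caN(S_f)$ on $\Res\pi$. Applying this to $\pi_1\oplus\pi_2$ proves full faithfulness. In particular $\caK_0$ is irreducible. It is the vacuum sector because $B_f\Omega=\Omega$.
\end{proof}

\subsection{String operators}

Let $\gamma=(v_0,v_1,\dots)$ be a self-avoiding half-infinite lattice path that starts at a vertex of $f$. Let $C$ be the corner of $S_f$ at $v_0$, and let $T_n$ be the path from $v_0$ to $v_n$. Let $J_n$ be the interval obtained from $S_{T_n}$ by removing the foot of the edge $v_nv_{n+1}$. Then $C\subset J_0\subset J_1\subset\cdots$.

By Lemma \ref{lem:tree} and \ref{N2}, $\caN(J_n)$ is the commutant in $\caA_{T_n}$ of the algebra of the removed foot. Therefore
\begin{equation}\label{eq:interlace}
\caA_{T_{n-1}}\subset\caN(J_n)\subset\caA_{T_n}.
\end{equation}
In other words, the spin chain along $\gamma$ is a copy of the net on a line, folded around $\gamma$.

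For $\rho\in\DHR(C)$, we define $\Phi_\gamma(\rho)$ to be $\rho\otimes\id$ on $\caN(J_n)\bt\caA_V$, for all $n$ and all finite $V$ disjoint from $\gamma$. By \ref{N5} and \eqref{eq:interlace}, this gives a unital endomorphism of $\caA$ that is trivial off $\gamma$. We have
\begin{equation}\label{eq:strict}
\Phi_\gamma(\rho\circ\sigma)=\Phi_\gamma(\rho)\circ\Phi_\gamma(\sigma).
\end{equation}
A morphism $t:\rho\to\sigma$ lies in $\caN(C)\subset\caA$ and intertwines $\Phi_\gamma(\rho)$ with $\Phi_\gamma(\sigma)$. We put $\Phi_\gamma(t)=t$.

\begin{lemma}\label{lem:string}
The endomorphism $\Phi_\gamma(\rho)$ fixes $B_g$ for all $g\ne f$. As a representation on $\caH$ it has finite energy, and $\Res\Phi_\gamma(\rho)=\caK_0^\rho$.
\end{lemma}

\begin{proof}
By construction, $\Phi_\gamma(\rho)$ is trivial on all corners except $C$, on the sides of edges in $\gamma$, and on the feet of edges not in $\gamma$. By \eqref{eq:Ne} it is also trivial on the sides of edges not in $\gamma$. So it is trivial on $\caN(S_g)$ for $g\neq f$, and it twists the action of $S_f$ by $\rho$. In particular, for $R\ni f$ the projectors $Q^\pi_R$ of this representation are those of $\pi_0$.
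\end{proof}

\begin{proposition}\label{prop:fusion}
If $\gamma$ lies in an allowed cone, then $\Phi_\gamma$ induces a strictly monoidal unitary equivalence $\DHR(C)\to\SSS$. The state $\omega_\caN$ is discrete.
\end{proposition}

\begin{proof}
Let $\pi\ne0$ have finite energy. By \ref{N5}, $\Res\pi\simeq\caK_0^\rho$ for some $\rho$. Lemmas \ref{lem:Res} and \ref{lem:string} then give $\pi\simeq\Phi_\gamma(\rho)$. This holds for every choice of $f$ and $\gamma$, and $\gamma$ can be chosen inside any cone. So $\pi$ is an anyon representation. Together with Lemma \ref{lem:finite energy}, this shows that the anyon representations are exactly the nonzero finite energy representations.

Each $\Phi_\gamma(\rho)$ therefore extends to an object of $\SSS$, which we denote in the same way, and every object is equivalent to one of these. The composite $\Res\circ\,\Phi_\gamma$ is the equivalence in \ref{N5}, so $\Phi_\gamma$ is fully faithful. Equation \eqref{eq:strict} extends to $\caB$ by normality. Tensor products of morphisms are preserved because $\Phi_\gamma(\rho)$ restricts to $\rho$ on $\caN(C)$. Discreteness follows from \ref{N2}.
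\end{proof}

\subsection{Braiding}

Take $f=[0,1]^2$. Let $\gamma_1$ run north from $(1,1)$, let $\gamma_2$ run east from $(1,0)$, and let $\gamma_3$ run west from $(0,1)$. Let $C_i$ be the corresponding corners of $S_f$, and write $\Phi_i=\Phi_{\gamma_i}$.

\begin{proposition}\label{prop:net model}
The equivalence $\Phi_1$ is braided. Hence $\omega_\caN$ realises $\Rep\caN$.
\end{proposition}

\begin{proof}
Let $\rho,\sigma\in\DHR(C_1)$. Choose $\sigma_2\in\DHR(C_2)$, $\rho_3\in\DHR(C_3)$, and unitary intertwiners
$$w:\caK_0^\sigma\to\caK_0^{\sigma_2},\qquad u:\caK_0^\rho\to\caK_0^{\rho_3}.$$
Let $J\subset S_f$ consist of $C_1$, the eastern side, and $C_2$. These arcs occur in this order because $S_f$ is clockwise. We have $w\in\caN(J)$, and $\rho_3$ is trivial on $\caN(J)$. So $\rho(w)=u^*wu$ on $\caK_0$, and \eqref{eq:net braiding} becomes
$$\beta_{\rho,\sigma}|_{\caK_0}=w^*u^*wu.$$

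By Lemmas \ref{lem:Res} and \ref{lem:string}, $w$ and $u$ are the restrictions to $\caK_0$ of unitary intertwiners
$$V:\Phi_1(\sigma)\to\Phi_2(\sigma_2),\qquad U:\Phi_1(\rho)\to\Phi_3(\rho_3).$$
Since $\gamma_2$ lies clockwise from $\gamma_1$, we may use $V$ in \eqref{eq:braiding}. The quadrant $\Lambda=(\frac12,\infty)\times(-\frac12,\infty)$ contains $\gamma_1$ and $\gamma_2$. So $V\in\caR'_{\Lambda^c}\subset\caR_{\Lambda_\varepsilon}$ by Proposition \ref{prop:HD}. For small $\varepsilon$, the cone $\Lambda_\varepsilon$ is allowed and misses $\gamma_3$. Hence $\Phi_3(\rho_3)$ fixes $V$, and
$$b_{\Phi_1(\rho),\Phi_1(\sigma)}=V^*\,\Phi_1(\rho)(V)=V^*U^*VU.$$
This morphism has the same restriction to $\caK_0$ as $\Phi_1(\beta_{\rho,\sigma})$. The two are equal because $\Res$ is faithful.
\end{proof}

\section{Finite dimensional spins}\label{sec:gap}

Write $\omega=\omega_\caN$, and let $\epsilon>0$. Since $\omega$ is locally normal, there is a projector $q\in B(\caH_v)$ of finite rank at least two whose translates satisfy
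$$\omega(1-q_v)\le\epsilon^2.$$
Put $q_f=\prod_{v\in f}q_v$. On the system with finite dimensional spins $q_v\caH_v$, consider
$$H_q=-\sum_fq_fB_fq_f.$$
Its terms need not commute.

\begin{proposition}\label{prop:truncation}
If $\epsilon$ is smaller than an absolute constant, there is a quasi-local automorphism $\alpha$ with $\omega\circ\alpha(q_v)=1$ for all $v$. The state $\omega_q$ that $\omega\circ\alpha$ induces on the spins $q_v\caH_v$ is pure and translation invariant, and it satisfies \eqref{eq:gap} for $H_q$ with $g=1/3$.
\end{proposition}

The operator $q_fB_fq_f$ need not be close to $B_f$ in norm, so $H_q$ is not a small perturbation of $H_\caN$. We compare it instead with another frustration free Hamiltonian for $\omega$. We then follow the stability strategy of Bravyi, Hastings and Michalakis \cite{BHM,MZ,NSY2}. We give the argument in full because our spins are infinite dimensional. Below, $c$ denotes absolute constants.

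\subsection{A frustration free comparison Hamiltonian}

Let $D_n(f)$ be the square of $(2n+1)^2$ faces centred at $f$. Put $\Pi=B_{D_1(f)}$ and
$$k_f=1-q_fB_fq_f,\qquad\tilde k_f=(1-\Pi)k_f(1-\Pi),\qquad p_f=k_f-\tilde k_f.$$

\begin{lemma}\label{lem:comparison}
We have $\tilde k_f\Omega=0$, $\ \tilde k_f\ge\frac12(1-B_f)$, and $\|p_f\|\le8\epsilon$.
\end{lemma}

\begin{proof}
The first claim holds because $\Pi\Omega=\Omega$. Put $h=1-B_f$, so that $k_f=q_fhq_f+(1-q_f)$. For any vector $\psi$,
$$\|h\psi\|^2\le2\|hq_f\psi\|^2+2\|(1-q_f)\psi\|^2=2\langle\psi,k_f\psi\rangle.$$
Since $h\le1-\Pi$, compressing this inequality gives the second claim.

By \eqref{eq:LTQO}, $\|(1-q_f)\Pi\|^2=\omega(1-q_f)\le4\epsilon^2$. Also $hq_f\Pi=-h(1-q_f)\Pi$. Hence $\|k_f\Pi\|\le4\epsilon$. The last claim follows from $p_f=k_f\Pi+\Pi k_f(1-\Pi)$.
\end{proof}

Let $H(0)=\sum_f\tilde k_f$ be the GNS Hamiltonian on $\caH$. It has $\caA^{\loc}\Omega$ as a core. By \eqref{eq:LTQO}, $B_D$ decreases to $|\Omega\rangle\langle\Omega|$ as $D$ grows. So, as quadratic forms,
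\begin{equation}\label{eq:H0}
2H(0)\ge N:=\sum_f(1-B_f)\ge1-|\Omega\rangle\langle\Omega|.
\end{equation}
For a finite set $L$ of faces and $s\in[0,1]$, put $H(s)=H(0)+s\sum_{f\in L}p_f$, and let $\tau^s_t$ be the dynamics it generates.

\subsection{The spectral flow}

We recall the spectral flow of \cite{HW,BMNS}. Fix a real even Schwartz function $\chi$ with $\int\chi=1$ whose Fourier transform is supported in $(-\frac14,\frac14)$. Define
$$\caF_s(x)=\int\chi(t)\,\tau^s_t(x)\,dt,\qquad G_s=\sum_{f\in L}\int\chi(t)\int_0^t\tau^s_{t'}(p_f)\,dt'\,dt.$$
Let $U_s\in\caA$ solve $\partial_sU_s=iG_sU_s$ with $U_0=1$. The commutator $i[H(s),G_s]=\sum_{f\in L}(\caF_s(p_f)-p_f)$ is bounded and norm continuous in $s$. Hence $U_s$ preserves the domain of $H(0)$, and differentiation gives
\begin{equation}\label{eq:flow}
U_s^*H(s)U_s=H(0)+\sum_{f\in L}y_f,\qquad y_f=\int_0^sU_r^*\caF_r(p_f)U_r\,dr.
\end{equation}

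We use the following standard locality properties of the flow. They hold for $\epsilon\le1$, uniformly in $L$ and $s$, and require no gap.
\begin{enumerate}[label=(F\arabic*)]
\item\label{F1} $\|y_f\|\le c\epsilon$ and $\dist(y_f,\caA_{D_n(f)})\le c\epsilon(1+n)^{-8}$.
\item\label{F2} As $L$ exhausts the faces, $\Ad U_1^*$ converges pointwise in norm to a quasi-local automorphism $\alpha$. It commutes with translations, and $\|\alpha(x)-x\|\le c\epsilon\|x\|$ for $x\in\caA_v$.
\end{enumerate}
These are consequences of the Lieb-Robinson bounds, convergence theorems and local approximation estimates of \cite[Sections 3--5]{NSY1}, which are proved there for spins of arbitrary dimension. Indeed, those results applied to the finite range dynamics $\tau^s$ show that $\caF_s(p_f)$ and the term of $G_s$ at $f$ converge as $L$ grows. They also show that both lie within $c_k\epsilon(1+n)^{-k}$ of $\caA_{D_n(f)}$ for every $k$. So $G_s$ comes from an interaction of strength $O(\epsilon)$ that decays faster than any power, uniformly in $L$. Applying the same results to this interaction gives \ref{F1} and \ref{F2}, as in \cite[Sections 6--7]{NSY1}.

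\subsection{Stability of the gap}

\begin{lemma}\label{lem:gap}
Let $\epsilon$ be smaller than an absolute constant. For all $L$ and $s\in[0,1]$, the vector $U_s\Omega$ is the unique ground state of $H(s)$, and the gap above it is at least $1/3$.
\end{lemma}

\begin{proof}
Call $s$ \emph{good} if $H(r)$ has a unique ground state and a gap of at least $1/4$ for all $r\le s$. By \eqref{eq:H0}, $s=0$ is good. The perturbation is bounded for fixed $L$, so the spectrum varies continuously with $s$. It therefore suffices to prove the lemma for good $s$, since the good values then form an open and closed subset of $[0,1]$.

Let $s$ be good. By the choice of $\chi$, each $\caF_r(p_f)$ with $r\le s$ commutes with the ground state projector of $H(r)$. So the derivative of $U_r^*H(r)U_r$ commutes with the ground state projector of that operator. By first order perturbation theory this projector is constant, and it equals $|\Omega\rangle\langle\Omega|$. Hence the self-adjoint operator $z_f=y_f-\omega(y_f)$ annihilates $\Omega$.

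Fix $f$, and put $\Pi_0=1$ and $\Pi_n=B_{D_n(f)}$ for $n\ge1$. By \ref{F1}, for $n\ge1$ there is $x_n\in\caA_{D_{n-1}(f)}$ with $\|z_f-x_n\|\le c\epsilon n^{-8}$. Equation \eqref{eq:LTQO} gives $\|x_n\Pi_n\|=\|x_n\Omega\|\le\|z_f-x_n\|$. Therefore
$$\|z_f\Pi_n\|\le c\epsilon(1+n)^{-8}\qquad\text{for all }n\ge0.$$
The projectors $E_n=\Pi_n-\Pi_{n+1}$ sum to $1-|\Omega\rangle\langle\Omega|$. Taking the geometric mean of the bounds for $m$ and $n$ gives $\|E_mz_fE_n\|\le c\epsilon(1+m)^{-4}(1+n)^{-4}$. By the Cauchy-Schwarz inequality,
$$|\langle\psi,z_f\psi\rangle|\le c\epsilon\Big(\sum_n(1+n)^{-4}\|E_n\psi\|\Big)^2\le c\epsilon\sum_n(1+n)^{-4}\|E_n\psi\|^2.$$
Now $E_n\le\sum_{g\in D_{n+1}(f)}(1-B_g)$, and each face $g$ lies in $(2n+3)^2$ of the squares $D_{n+1}(f)$. Summing over $f\in L$ gives $\sum_fz_f\ge-c\epsilon N$. With \eqref{eq:H0} and \eqref{eq:flow} we obtain
$$U_s^*H(s)U_s-\sum_{f\in L}\omega(y_f)\ge\big(\tfrac12-c\epsilon\big)N\ge\tfrac13\big(1-|\Omega\rangle\langle\Omega|\big)$$
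for small $\epsilon$. The left hand side annihilates $\Omega$, which proves the claim.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:truncation}]
Let $K=\sum_fk_f$. For local $x$ and large $L$ we have $[H(1),x]=[K,x]$. By Lemma \ref{lem:gap} and \ref{F2}, the pure translation invariant state $\omega\circ\alpha$ satisfies \eqref{eq:gap} for $K$ with $g=1/3$.

Each $q_v$ commutes with every $k_f$. Taking $x=q_v$ in \eqref{eq:gap} shows that $\omega\circ\alpha(q_v)\in\{0,1\}$. By \ref{F2} this number is at least $1-\epsilon^2-c\epsilon$, so it equals one.

Identify $\caH_v$ with $q_v\caH_v\otimes\ell^2(\mathbb{N})$ so that each $\psi\in q_v\caH_v$ becomes $\psi\otimes|0\rangle$. Then
\begin{equation}\label{eq:factorisation}
\omega\circ\alpha=\omega_q\otimes\omega_{\rm prod},
\end{equation}
where $\omega_{\rm prod}$ is the product state of the vectors $|0\rangle$. So $\omega_q$ is pure and translation invariant. On the spins $q_v\caH_v$, the terms of $K$ and $H_q$ differ by constants. Applying \eqref{eq:gap} to observables of these spins gives the gap inequality for $\omega_q$ and $H_q$.
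\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

\begin{proof}
Let $\caN$ be a nontrivial completely rational net. By Proposition \ref{prop:net model}, $\omega_\caN$ realises $\Rep\caN$. By Proposition \ref{prop:invariance}, so does the state \eqref{eq:factorisation}. Lemma \ref{lem:stacking} removes the product state. Thus the gapped ground state $\omega_q$ of $H_q$ realises $\Rep\caN$.

Reflection in the vertical axis preserves the forbidden direction and exchanges clockwise with counterclockwise. It therefore replaces $b_{\rho,\sigma}$ by $b_{\sigma,\rho}^*$, and the reflected model realises $(\Rep\caN)^{\rev}$.

The Levin-Wen ground state of $\caC$ is pure and gapped \cite[Section 2.1]{BK2}. It satisfies bounded spread Haag duality by \cite{OPR,NPW}. So it satisfies \eqref{eq:HD}, and $\SSS_f\simeq Z(\caC)$ by \cite[Theorem 1.1]{BK2}. By Proposition \ref{prop:LW}, it realises $Z(\caC)$.

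Now stack the Levin-Wen model of $\caC$, the model $H_q$ of $\caN_+$, and the reflected model of $\caN_-$, omitting any layer whose input is trivial. The tensor product of the ground states is a pure, translation invariant, gapped ground state of the sum of the Hamiltonians. Lemma \ref{lem:stacking} gives (i), (iii) and discreteness. By Lemma \ref{lem:basic}(a), the irreducible summands of an anyon representation are anyon representations, and by separability there are countably many of them. This gives (ii).
\end{proof}

By Proposition \ref{prop:invariance}, properties (i)--(iii) also hold for every gapped ground state obtained from this one by a quasi-local automorphism.

\appendix

\section{Invariance under quasi-local automorphisms}\label{app}

We prove Proposition \ref{prop:invariance}. The GNS representation of $\omega\circ\alpha$ is $\alpha$, acting on $\caH$. Put $\tR_X=\alpha(\caA_X)''$. We write $\mathcal X\subset_\delta\mathcal Y$ if every contraction in $\mathcal X$ is within $\delta$ of $\mathcal Y$.

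\subsection{Haag duality}

If $\Lambda\Subset\Lambda'$, the sum in \eqref{eq:quasilocal} over $v\in\Lambda$ and $v'\notin\Lambda'$ converges. So for each $\delta>0$ and each finite $E$ there is a finite $F$ with
\begin{equation}\label{eq:near}
\tR_{\Lambda\setminus F}\subset_\delta\caR_{\Lambda'},\qquad\tR_{\Lambda\cup E}\subset_\delta\caR_{\Lambda'\cup F}.
\end{equation}
These relations hold first for the $\rm C^*$-algebras, and they pass to weak closures by Kaplansky density and weak compactness. They also hold with $\caR$ and $\tR$ exchanged. In particular, both states have the same allowed algebra $\caB$.

We also use the implication
\begin{equation}\label{eq:averaging}
\|[x,y]\|\le\delta\ \text{ for all unitaries }y\in\caA_Y^{\loc}\quad\Longrightarrow\quad\dist(x,\caR_Y')\le\delta.
\end{equation}
To see this, note that each $\caA_V$ is generated by an increasing union of compact unitary groups. Averaging over them shows that the weakly closed convex hull of the $yxy^*$ meets $\caA_V'$ for each finite $V\subset Y$. By compactness it meets $\caR_Y'$.

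Let $x\in\tR'_{\Lambda^c}$ be a contraction, and choose $\Lambda\Subset\Lambda_1\Subset\Lambda_2\Subset\Lambda'$ with $\Lambda_1,\Lambda_2$ of the form $\Lambda_\varepsilon$. By \eqref{eq:near}, $\caR_{\Lambda_1^c\setminus E}\subset_\delta\tR_{\Lambda^c}$ for some finite $E$. By \eqref{eq:averaging}, $x$ is within $2\delta$ of
\begin{equation}\label{eq:finite change}
\caR'_{\Lambda_1^c\setminus E}=\caR'_{\Lambda_1^c}\vee\caA_E\subset\caR_{\Lambda_2\cup E}.
\end{equation}
By \eqref{eq:near} again, it is within $O(\delta)$ of some $\tR_{\Lambda'\cup F}$. Lemma \ref{lem:basic}(b) removes $F$, and letting $\delta\to0$ gives $x\in\tR_{\Lambda'}$. So $\omega\circ\alpha$ satisfies \eqref{eq:HD}. From here on, the roles of the two states are symmetric.

\subsection{Objects and tensor products}

Let $\pi$ be an anyon representation of $\omega$, and let $\Lambda\Subset\Lambda'$. Each set $\Lambda'\cup F$ lies in a cone, on whose algebra $\pi$ is unitarily implemented. By \eqref{eq:near}, the restriction of $\pi$ to $\alpha(\caA_\Lambda)$ is a norm limit of unitarily implemented maps. It therefore extends normally to $\tR_\Lambda$. By Lemma \ref{lem:basic}(a), $\pi\circ\alpha$ is an anyon representation of $\omega\circ\alpha$. By symmetry all anyon representations of $\omega\circ\alpha$ arise in this way, so this state is discrete. The same estimate shows that the objects of $\SSS(\omega)$ are normal on $\tR_\Lambda$ for allowed $\Lambda$.

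Thus, if $\rho\in\SSS(\omega)$ is localized in $\Lambda$, there is a unitary $u$ such that $\tilde\rho=\Ad u\circ\rho$ is an object of $\SSS(\omega\circ\alpha)$ localized in $\Lambda$. Suppose $Y\subset\Lambda^c$ and $\caA_Y\subset_\delta\alpha(\caA_{\Lambda^c})$. For a unitary $y\in\caA_Y$ we have $\rho(y)=y$ and $\|\tilde\rho(y)-y\|\le2\delta$. By \eqref{eq:averaging},
\begin{equation}\label{eq:u}
\dist(u,\caR_Y')\le2\delta.
\end{equation}
Take $Y=\Lambda_1^c\setminus E$ and use \eqref{eq:finite change} and \eqref{eq:near}. This shows that, for every $\Lambda'\Supset\Lambda$,
\begin{equation}\label{eq:u local}
u\text{ lies in the norm closures of both }\bigcup_F\caR_{\Lambda'\cup F}\text{ and }\bigcup_F\tR_{\Lambda'\cup F}.
\end{equation}
In particular $u\in\caB$. Choose such a unitary $u_\rho$ for each $\rho$. Then $\rho\mapsto\tilde\rho$ and $t\mapsto u_\sigma tu_\rho^*$, for $t:\rho\to\sigma$, define a unitary monoidal equivalence with tensorator $u_{\rho\circ\sigma}\,(u_\rho\rho(u_\sigma))^*$.

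\subsection{Braiding}

By naturality we may assume that $\rho,\sigma,\tilde\rho,\tilde\sigma$ are all localized in one allowed cone $\Lambda$. Write $u=u_\rho$ and $u'=u_\sigma$. We must show
\begin{equation}\label{eq:braided}
b_{\tilde\rho,\tilde\sigma}\,u\rho(u')=u'\sigma(u)\,b_{\rho,\sigma}.
\end{equation}
Choose an allowed cone $\Delta$ clockwise from $\Lambda$, and $\varepsilon>0$, such that $\Delta_{2\varepsilon}$ and $\Lambda_\varepsilon$ are allowed and disjoint. Let $\Delta^n\subset\Delta$ be the translate of $\Delta$ by $n$ along its axis. Choose unitary intertwiners $V_n:\sigma\to\sigma_n$ and $\tilde V_n:\tilde\sigma\to\tilde\sigma_n$ to objects of the respective categories localized in $\Delta^n$. Then $z_n=\tilde V_nu'V_n^*$ intertwines $\sigma_n$ with $\tilde\sigma_n$.

Apply \eqref{eq:u} to $z_n$, with $\Delta^n$ in place of $\Lambda$ and $Y=(\Delta_\varepsilon)^c$. By \eqref{eq:near} we may let $\delta\to0$ as $n\to\infty$. So $\dist(z_n,\caR_{\Delta_{2\varepsilon}})\to0$, and hence $\|\rho(z_n)-z_n\|\to0$.

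By \eqref{eq:u local}, both $\sigma_n(u)$ and $\tilde\sigma_n(u)$ converge to $u$ in norm. Since $z_n\sigma_n(u)=\tilde\sigma_n(u)z_n$, we also get $\|[z_n,u]\|\to0$.

For every $n$, the two sides of \eqref{eq:braided} equal
$$u'V_n^*\,\big(z_n^*u\rho(z_n)\big)\,\rho(V_n)\qquad\text{and}\qquad u'V_n^*\,\sigma_n(u)\,\rho(V_n)$$
respectively. Both middle factors converge to $u$ in norm. This proves \eqref{eq:braided} and completes the proof of Proposition \ref{prop:invariance}. \qed

\end{document}
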